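\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{ex}{Example}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathfrak H}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tch}{\widetilde{\operatorname{ch}}}
\newcommand{\DT}{\operatorname{DT}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\End}{\operatorname{End}}

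\title{Weil representation and semistable sheaves on abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In this paper we use the Weil representation on the derived category to
construct and to count semistable sheaves of arbitrary rank on abelian
threefolds. Let $A$ be a complex abelian threefold and let
$$v=(r,c,b,n)\in H^0\oplus H^2\oplus H^4\oplus H^6$$
be an integral Hodge class on $A$. On an abelian surface, by the work of Mukai
and Yoshioka (see \cite{Y1}), the existence of semistable sheaves with a given
Chern character is governed by a quadratic form. In dimension three the even
cohomology is a half-spin representation of $\Spin_{6,6}$, and the role of this
form passes to Igusa's quartic invariant $\De$. We call $v$ {\it positive} if
$\De(v)>0$ and $c^2-2rb=\om^2$ for a real ample class $\om$. When $r\neq0$ the
condition $\De(v)>0$ reads
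$$|c^3-3rcb+3r^2n|<\om^3.$$

Our first result (Theorem \ref{exist}) is that {\it on every abelian threefold,
every positive class with $r>0$ is the Chern character of a semistable sheaf}.
This holds for slope semistability with respect to any polarization, and for
Gieseker semistability with respect to a general one. In the latter case the
sheaf is stable if $v$ is primitive. The theorem also holds for sheaves twisted
by a Brauer class. The inequality above is the attractor bound proposed by
Douglas, Reinbacher and Yau \cite{DRY} as a sufficient condition for the
existence of stable sheaves on Calabi--Yau threefolds. Their conjecture asks for
reflexive slope stable sheaves, whereas ours are only known to be torsion free.

The sheaves are found by counting them. Let $\DT(A,v)$ be the reduced
Donaldson--Thomas invariant, which counts semistable sheaves of class $v$ modulo
the action of $\hat A\times A$. Our second result (Theorems \ref{main} and
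\ref{formula}) is that {\it for a primitive positive class, $\DT(A,v)$ depends
only on the orbit of $v$ under $\Spin_{6,6}(\Z)$}. In particular it does not
depend on $A$, and it always equals a count of curves. If $v$ is projective
(this is a congruence condition, satisfied for instance when $\De(v)$ is square
free), then in every rank
$$\DT(A,v)=a(\De(v)),$$
where the numbers $a(D)$ are the coefficients of the Jacobi form
\begin{equation}\label{jac}
\sum_{d,n}a(4d-n^2)\,y^nz^d=(y+2+y^{-1})\prod_{m\ge1}
\frac{(1+yz^m)^2(1+y^{-1}z^m)^2}{(1-z^m)^4}.
\end{equation}
These statements are the sheaf-theoretic form of the predictions of U-duality
for the six-torus (see \cite{MMS}, \cite{SSY}, \cite{Sen}). For primitive classes
that are not projective we obtain the reduction to curves, but no closed formula.

The Weil representation of \cite{P} (see also \cite{Or}) gives an action on
$D^b(A)$ of a central extension of an arithmetic group which depends on $A$.
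Oberdieck, Piyaratne and Toda \cite{OPT} proved that the invariants with
$\De\ge0$ are preserved by this action. The invariants of rank one for curve
classes of type $(1,1,d)$ were found by Bryan, Oberdieck, Pandharipande and Yin
\cite{BOPY} and by Oberdieck and Shen \cite{OS}. However, the group attached to a
fixed $A$ is usually too small to move a class to rank one. For a very general
principally polarized threefold it acts on cohomology through $\SL_2(\Z)$.
We therefore let $A$ vary, allowing a Brauer class to appear on the way, and
realize each elementary transformation in $\Spin_{6,6}(\Z)$ by an autoequivalence
of a different threefold. The idea of alternating deformations with
Fourier--Mukai functors was used by Yoshioka \cite{Y1} for surfaces. Hotchkiss
and Perry \cite{HP} used it for twisted abelian threefolds, taking suitably
chosen classes to curve classes in order to prove the period-index conjecture.
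We rely on their obstruction theory, which extends that of Gulbrandsen \cite{Gu}.
There are two new ingredients. One is a specialization argument that compares
the counts even when strictly semistable sheaves appear on the special fibre.
The other is the construction of enough untwisted fibres to obtain the whole
group.

Section 1 contains the linear algebra of the half-spin lattice. In section 2 we
discuss twisted sheaves and their stability. In section 3 we attach a number
$N(v)$ to a class $v$, and in section 4 we identify it with the count on an
arbitrary threefold. The invariance of $N$ and the closed formula are proved in
section 5, and the existence theorem in section 6.

All schemes are over $\mathbb C$. A polarization is a rational ample class. We
write products in exterior algebras without the sign $\wedge$ when no confusion
can arise.

\section{The half-spin lattice}

Let $V$ be a free abelian group of rank $6$ with a fixed isomorphism
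$\La^6V\simeq\Z$, and let $S=\La^{ev}V$. A marking of an abelian threefold $A$ is
an isomorphism $H^1(A,\Z)\simeq V$ respecting orientations. It identifies $S$
with $H^{ev}(A,\Z)$, which is the image of the topological Chern character. For
an oriented basis $e_1,\dots,e_6$ of $V$ we put $f_1=e_1e_2$, $f_2=e_3e_4$,
$f_3=e_5e_6$.

An element $(\xi,x)\in V\oplus V^*$ acts on $\La V$ by $\xi\wedge+\iota_x$.
For $\eta\in\La^2V$ let $e^\eta$ denote multiplication by $\exp\eta$. For
$\ga\in\La^2V^*$ let $u(\ga)=\exp(\iota_\ga)$, where
$\iota_{x\wedge y}=\iota_y\iota_x$. These operators form two abelian groups $U^+$
and $U^-$ of automorphisms of $S$. Put $P^\pm=U^\pm\rtimes\SL(V)$. The group
$\Ga$ generated by $P^+$ and $P^-$ is the image of $\Spin_{6,6}(\Z)$. It
normalizes the action of $V\oplus V^*$.

For $v=(r,c,b,n)\in S_\R$ we call $r=r(v)$ the rank and set
$$q(v)=\tfrac12c^2-rb,\qquad t(v)=r^2n-rcb+\tfrac13c^3.$$
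If $r\ne0$, then
\begin{equation}\label{kappa}
\kappa(v):=e^{-c/r}v=(r,\,0,\,-q/r,\,t/r^2).
\end{equation}
The Pfaffian on $\La^4V\simeq\La^2V^*$ takes the value $d_1d_2d_3$ on
$d_1f_2f_3+d_2f_1f_3+d_3f_1f_2$. Igusa's invariant \cite{Ig} is the
$\Spin_{6,6}$-invariant quartic form $\De$ normalized by
\begin{equation}\label{igusa}
r^2\De(v)=4\Pf(q(v))-t(v)^2.
\end{equation}

\begin{lem}\label{comm}
Suppose that $\langle\eta,\ga\rangle=0$. If $\ga$ is decomposable, then
$u(\ga)e^\eta u(-\ga)\in P^+$. If $\eta$ is decomposable, then
$e^{-\eta}u(\ga)e^\eta\in P^-$.
\end{lem}

\begin{proof}
The two statements are symmetric, so we prove the first. Choose a basis with
$\ga=k\,e_1^*\wedge e_2^*$. It suffices to treat $\eta=e_ie_j$ with $i<j$ and
$j\ge3$. If $i\ge3$, the operators commute. Otherwise
$D=[\iota_\ga,\eta]=\pm k\,e_j\iota_{e^*_{3-i}}$ commutes with $\iota_\ga$ and
with $\eta$. The conjugate is then $e^\eta\exp(D)$, and $\exp(D)$ is an
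elementary matrix in $\SL(V)$.
\end{proof}

\begin{lem}\label{rank}
If $v\ne0$, then $r(u(\ga)v)$ is a nonzero polynomial in $\ga$. If
$\De(v)\neq0$, it remains nonzero on each coordinate hyperplane $\ga_{ij}=0$.
\end{lem}

\begin{proof}
The polynomial is $\sum_I v_I\Pf(\ga_I)$, where $I$ runs over the even subsets of
$\{1,\dots,6\}$ and $v_I$ are the coordinates of $v$. Different Pfaffians have no
monomial in common. Only the one with $I=\{i,j\}$ vanishes on the hyperplane
$\ga_{ij}=0$, and $\De(e_ie_j)=0$.
\end{proof}

\begin{defi}
A vector $v\in S$ is {\it projective} if, for every prime $p$, its reduction
modulo $p$ is not annihilated by any nonzero element of $(V\oplus V^*)/p$.
\end{defi}

This property is $\Ga$-invariant and implies that $v$ is primitive. Let us write
$$[d_1,d_2,d_3;n]=1-d_1f_2f_3-d_2f_1f_3-d_3f_1f_2+nf_1f_2f_3.$$
For this vector $\De=4d_1d_2d_3-n^2$. The next proposition belongs to the theory
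of higher composition laws (see \cite{Bh}, \cite{Kr}). We give a proof in the
form that we need.

\begin{prop}\label{orbits}
Let $v\in S$ be primitive with $\De(v)>0$.

(a) The orbit $\Ga v$ contains a vector $[d_1,d_2,d_3;n]$ with $d_i>0$ and
$d_1\mid d_2\mid d_3$. The vector $v$ is projective if and only if
$\gcd(n,d_2)=1$.

(b) If $v$ is projective, then $\Ga v$ contains a vector $[1,1,d;n]$.
\end{prop}

\begin{proof}
(a) The operators $e^{e_ie_j}$ and $u(e_i^*\wedge e_j^*)$ act on the pair of
coordinates $(r,c_{ij})$ as the elementary generators of $\SL_2(\Z)$. Together
with Lemma \ref{rank}, this shows that the orbit contains vectors of positive
rank. Let $r$ be the least such rank. Every vector of rank $r$ in the orbit has
$r\mid c$, by minimality. We can then make $c=0$ using $U^+$, without changing
$b$ modulo $r$. When $c=0$, the operator $u(e_i^*\wedge e_j^*)$ preserves the
rank and produces the component $\iota_{e_i^*\wedge e_j^*}b$ in degree two. Hence
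$r\mid b$ for every vector of rank $r$ in the orbit. Now take such a vector with
$c=0$ and apply this conclusion to its image under $u(e_5^*\wedge e_6^*)$. We get
$r\mid n$, so $r=1$.

Thus we may assume that $v=(1,0,-\beta,n)$, with $\Pf(\beta)>0$ by
\eqref{igusa}. The normal form for alternating matrices gives the required
vector. An element $(\xi,x)$ annihilates it modulo $p$ exactly when
$\xi\equiv0$, $\iota_x\beta\equiv0$ and $nx\equiv0$. There is a nonzero solution
exactly when $p$ divides $n$ and $d_2$.

(b) The operator $u(k\,e_1^*\wedge e_2^*)$ replaces $f_1$ by $f_1+k$ in
$[d_1,d_2,d_3;n]$. Following it by the element of $U^+$ that removes the
component of degree two, we obtain
$$[d_1-kn+k^2d_2d_3,\ d_2,\ d_3;\ n-2kd_2d_3].$$
There are similar moves for the other two indices. The entries $d_i$ stay
positive because $\De>0$. The move with index $3$ and $k=1$ gives
$[d_1,d_2,d_3';n']$ with $d_3'$ and $n'$ prime to $d_2$. Choose $k$ with
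$d_1-kn'\equiv1\pmod{d_2}$ and $k\equiv0\pmod{d_3'}$, and make the move with
index $1$. The three entries are now pairwise coprime, so the elementary divisors
are $(1,1,d)$.
\end{proof}

On a marked threefold $A$ we regard a real class of type $(2,2)$ as a Hermitian
form on the cotangent space. Its determinant is its Pfaffian. A Hodge class $v$
is positive, in the sense of the introduction, exactly when $\De(v)>0$ and $q(v)$
is positive definite. Note that $\NS(\hat A)\subset\La^2V^*$.

\begin{lem}\label{pos}
Let $v$ be a positive class on $A$ and let $\ga\in\NS(\hat A)$. If $u(\ga)v$ has
nonzero rank, then it is positive.
\end{lem}

\begin{proof}
Let $\Omega$ be the open subset $\De>0$ of $\bigoplus_pH^{p,p}(A,\R)$. By
\eqref{igusa}, on $\Omega$ the form $q$ is degenerate only along the set
$\{r=0,\ c^3=0\}$, which has codimension two. Hence, away from this set, the
signature of $q$ is constant on each connected component of $\Omega$. The path
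$u(s\ga)v$, $0\le s\le1$, lies in $\Omega$.
\end{proof}

\section{Twisted sheaves and general polarizations}

In this section we fix $v\in S$ with $r>0$ and $\De(v)>0$. Since $\Pf(q(v))>0$,
there is a unique primitive $\theta=\theta_v\in\La^2V$ such that $\theta^3>0$ and
$\theta^2$ is a positive multiple of $q(v)$. Let $\HH_v$ be the Siegel space of
complex structures on $V^*_\R$ for which $\theta$ is a polarization. We call the
corresponding marked threefolds $A=V_\R^*/V^*$ {\it admissible} for $v$. If $v$
is a positive Hodge class on $A$, then $A$ is admissible. On an arbitrary
admissible threefold $\kappa(v)\in\Q[\theta]$ is a Hodge class, but $c$ need not
be one.

Put $B=c/r$, choose $m$ with $mB$ integral, and consider the cover
$\wt A=V^*_\R/mV^*$ of $A$. The group $V^*/mV^*$ of deck transformations acts
projectively on the topological line bundle $L_B$ on $\wt A$ with Chern class
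$B$. A {\it twisted sheaf} $F$ on $A$ is a coherent sheaf $\wt F$ on $\wt A$
with a projective action of this group having the opposite multiplier. This is
the usual category of sheaves twisted by the Brauer class of $B$, and it does not
depend on the cover. Let $\tch(F)\in H^{ev}(A,\Q)$ be the class that pulls back
to $\ch(\wt F)$. The {\it class} of $F$ is $e^B\tch(F)$. It lies in $S$, since
$\wt F\otimes L_B$ descends to topological K-theory of $A$.

Thus a sheaf of class $v$ is a twisted sheaf with $\tch=\kappa(v)$. This notion
does not change when $v$ is replaced by $e^\eta v$, $\eta\in\La^2V$. If $c$ is a
Hodge class, then $L_B$ can be taken holomorphic, and sheaves of class $v$ are
ordinary sheaves on $A$ with Chern character $v$.

The quotient of $\HH_v$ by a sufficiently small congruence subgroup is a smooth
connected quasi-projective variety $\mathcal S_v$. It carries an abelian scheme
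on which $\kappa(v)$ and $B\bmod\La^2V$ are defined. All our families are pulled
back from it. On a very general fibre the ring of rational Hodge classes is
$\Q[\theta]$.

Let $F$ be torsion free of class $v$ and let $F'\subset F$ have rank $r'$ with
$0<r'<r$. For a polarization $h$ we set
$$\de=(0,\de_1,\de_2,\de_3)=\tch(F')/r'-\tch(F)/r,\qquad
\de_h=(\de_1h^2,\ \de_2h,\ \de_3),$$
and we order such triples lexicographically. We say that $F$ is {\it
$k$-semistable} if, for every $F'$, the tuple of the first $k$ entries of $\de_h$
is $\le0$. For $k=1$ this is slope semistability. For $k=3$ it is Gieseker
semistability, which we call simply semistability. By the uniqueness of
Harder--Narasimhan filtrations, $F$ is $k$-semistable if and only if $\wt F$ is.
The standard results on boundedness, openness, semistable reduction and moduli
spaces hold for twisted sheaves (see \cite{HL}, \cite{Li}, \cite{Y2}).

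\begin{defi}
The polarization $h$ is {\it general} for $(A,v)$ if the following holds for
$k=1$ and $k=2$. Whenever $F$ is $k$-semistable of class $v$ and the first $k$
entries of $\de_h$ vanish for a subsheaf $F'$, one has $\de_1=\dots=\de_k=0$.
\end{defi}

It is enough to test saturated subsheaves. Indeed, in the situation of the
definition, $k$-semistability shows that saturation does not change
$\de_1,\dots,\de_k$.

\begin{lem}\label{general}
(a) Let $h$ be general. If $v$ is primitive, then every semistable sheaf of class
$v$ is stable. If $c$ is a Hodge class, then (semi)stability of a sheaf of class
$v$ agrees with the usual Gieseker (semi)stability on $A$.

(b) For every polarization $h$ there is a general polarization $h_0$ with the
following property. If $F$ has class $v$ and is slope semistable for $h$ or for
$h_0$, and $F'\subset F$ is saturated with $\de_1h^2\ne0$, then $\de_1h_0^2$ is
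nonzero and has the same sign as $\de_1h^2$.

(c) In a family with a relative polarization $h$, the set of fibres on which $h$
is general is Zariski open.
\end{lem}

\begin{proof}
(a) If $F$ is semistable and $\de_h=0$, then $\de=0$. So $F'$ has class
$(r'/r)v$, which is impossible for primitive $v$. The usual Gieseker stability is
defined by $e^B\de$ in place of $\de$. This substitution does not change $\de_1$.
It does not change $\de_2$ if $\de_1=0$, and it does not change $\de_3$ if
$\de_1=\de_2=0$. Since $h$ is general, the two notions agree successively for
$k=1,2,3$.

(b) Let $U$ be a compact neighbourhood of $h$ in the real ample cone. The sheaves
of class $v$ that are slope semistable for some element of $U$ form a bounded
family (apply \cite[\S6]{GT} on $\wt A$). Consider their saturated subsheaves
with $\de_1h'^2\ge0$ for some $h'\in U$. The corresponding quotients become
globally generated after a fixed twist, and the degrees of effective divisors
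with respect to the elements of $U$ are uniformly comparable. So the $h$-slopes
of these quotients are bounded above. By Grothendieck's lemma \cite[1.7.9]{HL},
only finitely many classes $\de$ occur.

A nonzero $\de_1$ or $\de_2$ defines a nonzero polynomial $\de_1h'^2$ or
$\de_2h'$ in $h'\in\NS(A)_\Q$, by the Hodge index and hard Lefschetz theorems. It
remains to take $h_0$ sufficiently close to $h$ and outside the zero sets of
these finitely many polynomials.

(c) Slope semistable sheaves of class $v$ and their saturated subsheaves of the
same slope form bounded families. So the set where $h$ is not general is
constructible. It is stable under specialization: a $k$-semistable sheaf has a
$k$-semistable limit \cite[2.B.1]{HL}, and a subsheaf has a limit with the same
$\de$ by the properness of the Quot scheme.
\end{proof}

Note that in (b) slope semistability for $h_0$ implies slope semistability for
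$h$.

\section{Counting sheaves in families}

We keep the notation of section 2 and assume that $v$ is primitive. The group
$\hat A\times\wt A$ acts on twisted sheaves by tensor products and translations.
A deck transformation acts in the same way as a torsion point of $\hat A$. The
quotient $G$ of $\hat A\times\wt A$ by these relations is the identity component
of the group of autoequivalences. When $c$ is a Hodge class,
$G\simeq\hat A\times A$.

A stable sheaf $F$ of class $v$ has finite stabilizer in $G$. Indeed, suppose
that an abelian subvariety $C\subset\hat A\times\wt A$ fixes $F$. Then the family
of transforms of $\wt F$ over $C$ is the exterior product of $\wt F$ with a line
bundle on $C$. The component of its Chern character in
$H^1(C)\otimes H^*(\wt A)$ therefore vanishes. This means that
$\iota_x\kappa(v)\pm\xi\wedge\kappa(v)=0$ for all $(\xi,x)\in H_1(C,\Q)$. By
\eqref{kappa} we get $\xi=0$ and $\iota_x\theta^2=0$, so $C=0$.

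For general $h$ let $M(A,h,v)$ be the projective moduli scheme of stable sheaves
of class $v$. We define $\DT(A,h,v)$ as the orbifold Euler characteristic of
$[M(A,h,v)/G]$, weighted by the Behrend function of this stack. We will use the
following two results.

\begin{thm}[Hotchkiss--Perry \cite{HP}; see also \cite{Gu}]\label{HPthm}
Consider a family of twisted abelian threefolds over a smooth connected curve
$T$. Let $M$ be a $G$-invariant open subspace of the relative moduli space of
simple sheaves of class $v$, with finite stabilizers. Then $[M/G]$ has a
symmetric perfect obstruction theory relative to $T$. If $M$ is proper over $T$,
the degree of the virtual class of $[M_s/G_s]$ is independent of $s\in T$.
\end{thm}

In our applications the fibres $M_s$ are projective, and this degree is the
weighted Euler characteristic by Behrend's theorem \cite{Be}.

\begin{thm}[Oberdieck--Piyaratne--Toda \cite{OPT}]\label{OPTthm}
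Let $\DT_h(A,w)$ be the reduced generalized Donaldson--Thomas invariant counting
Gieseker $h$-semistable sheaves of Chern character $w$ on an abelian threefold
$A$, extended by the rule $\DT_h(A,-w)=\DT_h(A,w)$. If $\De(w)\ge0$, then
$\DT_h(A,w)$ is independent of $h$ and is invariant under all autoequivalences of
$D^b(A)$.
\end{thm}

We denote this number by $\DT(A,w)$. When all semistable sheaves of class $w$ are
stable, it is the weighted Euler characteristic of their moduli space modulo
$\hat A\times A$. So by Lemma \ref{general}(a),
\begin{equation}\label{agree}
\DT(A,h,v)=\DT(A,v)\quad\text{if $c$ is a Hodge class and $h$ is general.}
\end{equation}
The only autoequivalences that we need are the lower unipotent elements in the
Weil representation of \cite{P}, that is, the Fourier--Mukai conjugates of tensor
products with line bundles on $\hat A$. They act on cohomology by the operators
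$u(\ga)$. Hence, for $\De(w)\ge0$,
\begin{equation}\label{weil}
\DT(A,u(\ga)w)=\DT(A,w),\qquad \ga\in\NS(\hat A).
\end{equation}

By Theorem \ref{HPthm}, the number $\DT(A,h,v)$ is constant in a connected
algebraic family in which $h$ is a general polarization on every fibre. The
polarization $\theta$ is general on a very general fibre over $\mathcal S_v$. By
Lemma \ref{general}(c) it is therefore general over a nonempty Zariski open
subset.

\begin{defi}
We denote by $N(v)$ the value of $\DT(A,\theta_v,v)$ on this open subset. For
vectors of negative rank we put $N(v)=N(-v)$ and $\theta_v=\theta_{-v}$.
\end{defi}

Thus $N$ is defined on all primitive vectors with $\De>0$ and $r\neq0$. It is
$P^+$-invariant, since $U^+$ does not change the moduli problem and $\SL(V)$ only
changes the marking.

On a special fibre there may be strictly $\theta$-semistable sheaves, and a
general polarization of that fibre need not extend to the neighbouring ones.
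Nevertheless, we have the following result.

\begin{prop}\label{special}
Every admissible threefold $A$ has a general polarization $h_0$ such that
$\DT(A,h_0,v)=N(v)$.
\end{prop}

\begin{proof}
Take $h_0$ as in Lemma \ref{general}(b), with $h=\theta$. Choose a smooth
connected curve $T\to\mathcal S_v$ with a point $0$ mapping to $A$, such that on
the very general fibre the Hodge ring is $\Q[\theta]$. After shrinking $T$ we will
construct a proper family of moduli spaces with fibre $M(A,h_0,v)$ over $0$ and
fibres $M(A_s,\theta,v)$ over $s\ne0$. The assertion then follows from Theorem
\ref{HPthm}.

Let $\mathfrak M$ be the stack over $T$ of $\theta$-slope semistable sheaves of
class $v$. It is of finite type. The torsion free quotients of these sheaves that
have the same slope, and rank strictly between $0$ and $r$, have only finitely
many Hilbert polynomials. Let $Q\to\mathfrak M$ be the relative Quot space for
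these polynomials. It is proper over $\mathfrak M$. Shrink $T$ around $0$ so that
each irreducible component of $Q$ either dominates $T$ or lies over $0$.

The kernels parametrized by a component have a constant class $\de$. For a
dominating component $\de\in\Q[\theta]$, so $\de_1=0$ and $\de_2\in\Q\theta^2$.
Then $\de_\theta$ and $\de_{h_0}$ have the same sign, and they are nonzero
because $v$ is primitive. Call a component {\it destabilizing} if
$\de_{h_0}>0$. Let $\mathfrak U\subset\mathfrak M$ be the open complement of the
images of the destabilizing components.

For $s\neq0$ the fibre $\mathfrak U_s$ consists of the $\theta$-semistable
sheaves, all of which are stable. The fibre $\mathfrak U_0$ consists exactly of
the $h_0$-semistable sheaves. Indeed, by the choice of $h_0$ every such sheaf
lies in $\mathfrak M_0$. Conversely, suppose that a sheaf in $\mathfrak M_0$ is
not $h_0$-semistable. Its maximal $h_0$-destabilizing subsheaf is saturated and
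has $\de_1h_0^2\ge0$. Hence it has $\de_1\theta^2=0$, and it gives a point on a
destabilizing component of $Q$.

So $\mathfrak U$ defines a $G$-invariant open subspace $M$ of the moduli space of
simple sheaves, with the desired fibres. It is proper over $T\setminus\{0\}$, and
$M_0$ is proper. It remains to check the valuative criterion for a discrete
valuation ring $R$ dominating the local ring of $0$. Let $\pi$ be a uniformizer.
Two extensions of the same generic fibre admit a morphism that is an isomorphism
generically and is nonzero modulo $\pi$. If both special fibres are $h_0$-stable,
this morphism is an isomorphism. This proves separatedness.

For existence we adapt Langton's argument (see \cite[2.B.1]{HL}). A sheaf in the
generic fibre of $\mathfrak U$ has a flat extension $F_1$ whose special fibre
$\bar F_1$ is $\theta$-slope semistable. If $\bar F_j$ is not $h_0$-semistable,
let $D_j$ be its maximal $h_0$-destabilizing subsheaf and put
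$F_{j+1}=\ker(F_j\to\bar F_j/D_j)$. There is an exact sequence
\begin{equation}\label{langton}
0\to\bar F_j/D_j\to\bar F_{j+1}\to D_j\to0.
\end{equation}
Its outer terms are $\theta$-slope semistable of the same slope, so
$\bar F_{j+1}$ is again in $\mathfrak M_0$.

Suppose that the process does not stop. By \eqref{langton}, the reduced
$h_0$-Hilbert polynomial of $D_{j+1}$ is at most that of $D_j$, with equality only
if $D_{j+1}\to D_j$ is injective. The sheaves $D_j$ have only finitely many
classes. Hence there is $j_0$ such that for $j\ge j_0$ this map is an isomorphism
and \eqref{langton} splits. As in Langton's proof, $F_{j_0}/F_{j_0+l}$ is then a
quotient of $F_{j_0}/\pi^l$ which is flat over $R/\pi^l$ and lifts
$\bar F_{j_0}/D_{j_0}$, for every $l$. So the Quot scheme of $F_{j_0}$ has a
component through this point that dominates $\operatorname{Spec}R$. The geometric
generic fibre of $F_{j_0}$ therefore has a subsheaf with the class of $D_{j_0}$.
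This gives a point on a destabilizing component of $Q$, contrary to the
assumption that the generic fibre lies in $\mathfrak U$.
\end{proof}

\section{Removing the twist}

Let $A$ be admissible for $v$, and let $V_\R^*=E_1\oplus E_2\oplus E_3$ be a
$\theta$-orthogonal decomposition into complex lines. Choose real coordinates
$x_j,y_j$ on $E_j$ such that $\theta=\sum dx_j\wedge dy_j$ and $x_j+iy_j$ is
holomorphic. For $\tau=(\tau_1,\tau_2,\tau_3)$ with $\operatorname{Im}\tau_j>0$,
let $A_\tau$ be the admissible threefold with holomorphic coordinates
$x_j+\tau_jy_j$. Then $A=A_{(i,i,i)}$.

\begin{lem}\label{untwist}
There are points $\tau$ arbitrarily close to $(i,i,i)$ such that $e^\eta v$ is a
Hodge class on $A_\tau$ for some $\eta\in\La^2V$. If $E_1$ is the plane of a
nonzero decomposable element $\ga\in\La^2V^*$, then we can require in addition
that $\langle\eta,\ga\rangle=0$.
\end{lem}

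\begin{proof}
Since $\kappa(v)$ is a Hodge class, we only need $c+r\eta$ to have type $(1,1)$.
A real $2$-form $\phi$ has type $(1,1)$ on $A_\tau$ if and only if
$\phi(w_j,w_k)=0$ for $j<k$, where $w_j=\partial_{y_j}-\tau_j\partial_{x_j}$. For
$$\phi_0=(dx_1dy_2+dx_2dy_1)+(dx_2dy_3+dx_3dy_2)+(dx_1dx_3+dy_1dy_3)$$
these equations are
$$\tau_2-\tau_1=0,\qquad\tau_3-\tau_2=0,\qquad\tau_1\tau_3+1=0.$$
The point $(i,i,i)$ is a solution at which the Jacobian is invertible. Fix a
neighbourhood of this point, and let $C$ be the set of real forms that have type
$(1,1)$ on $A_\tau$ for some $\tau$ in it. By the implicit function theorem,
$\phi_0$ is an interior point of $C$. Since $C$ is a cone, it contains
arbitrarily large balls, so it meets $c+r\La^2V$.

For the second statement, note that $C$ is stable under adding multiples of
$dx_1dy_1$, and that $\langle dx_1dy_1,\ga\rangle\ne0$. The group
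$\{\eta:\langle\eta,\ga\rangle=0\}$ therefore maps onto a lattice of full rank in
$\La^2V_\R/\R\,dx_1dy_1$. The same argument applies in this quotient.
\end{proof}

\begin{thm}\label{count}
Let $v$ be primitive with $r>0$ and $\De(v)>0$. Then $\DT(A,h,v)=N(v)$ for every
admissible $A$ and every general $h$. In particular, $\DT(A,w)=N(w)$ for every
primitive positive Hodge class $w$ of nonzero rank on $A$.
\end{thm}

\begin{proof}
If $c$ is a Hodge class, then $\DT(A,h,v)$ does not depend on the general
polarization $h$, by \eqref{agree}. In this case Proposition \ref{special} gives
the result. This also proves the last statement.

In general, choose the lines $E_j$ to be orthogonal for both $\theta$ and $h$.
Then $h$ is a polarization on every $A_\tau$. The pairs $(A_\tau,h)$ lie in an
algebraic family, whose base is a component of the relative N\'eron--Severi
scheme over $\mathcal S_v$. By Lemma \ref{general}(c), for $\tau$ close to
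$(i,i,i)$ they lie in the connected component of $(A,h)$ in the locus where $h$
is general. Hence $\DT(A_\tau,h,v)=\DT(A,h,v)$. By Lemma \ref{untwist} we can
choose such a $\tau$ for which some $e^\eta v$ is a Hodge class. Then
$$\DT(A_\tau,h,v)=\DT(A_\tau,h,e^\eta v)=N(e^\eta v)=N(v).\qedhere$$
\end{proof}

\section{Invariance under the spinor group}

\begin{thm}\label{main}
The function $N$ extends to a $\Ga$-invariant function on the set of all
primitive vectors in $S$ with $\De>0$. For every abelian threefold $A$ and every
primitive positive class $v$ on it, one has $\DT(A,v)=N(v)$.
\end{thm}

\begin{proof}
We already know that $N$ is $P^+$-invariant on vectors of nonzero rank. In the
first three steps we prove that $N(v')=N(v)$ whenever $v$ and $v'=u(\ga)v$ both
have nonzero rank.

{\it Step 1: $\ga$ is decomposable and $\langle\theta_v,\ga\rangle\ne0$.}
Replacing $v$ by $-v$ if necessary, we assume that $r(v)>0$. The plane $E_1$ of
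$\ga$ is nondegenerate for $\theta_v$. So it is part of a $\theta_v$-orthogonal
decomposition into complex lines for some point of $\HH_v$. Lemma \ref{untwist}
gives $\tau$ and $\eta$, with $\langle\eta,\ga\rangle=0$, such that $w=e^\eta v$
is a Hodge class on $A_\tau$. This class is positive. Since $E_1$ is a complex
line for $A_\tau$, we have $\ga\in\NS(\hat A_\tau)$.

By Lemma \ref{comm}, $u(\ga)w\in P^+v'$. In particular $u(\ga)w$ has nonzero
rank, so it is positive by Lemma \ref{pos}. Now Theorem \ref{count} and
\eqref{weil} give
$$N(v)=N(w)=\DT(A_\tau,w)=\DT(A_\tau,u(\ga)w)=N(u(\ga)w)=N(v').$$

{\it Step 2: $\ga=x\wedge y$ is any nonzero decomposable element.}
For $z\in V^*$ put
$$v''=u(x\wedge z)v=u(x\wedge(z-y))v'.$$
Each of $\theta_v(x,z)$, $\theta_{v'}(x,z-y)$ and $r(v'')$ is a nonzero polynomial
in $z$. Choose $z$ for which all three are nonzero. By Step 1,
$N(v)=N(v'')=N(v')$.

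{\it Step 3: $\ga$ is arbitrary.}
Identify $\La^2V^*$ with $\Z^{15}$ using the basis $e_i^*\wedge e_j^*$, and put
$\rho(\zeta)=r(u(\zeta)v)$. By Step 2, $N(u(\zeta)v)$ does not change when we
alter one coordinate of $\zeta$, provided that $\rho$ is nonzero before and
after. If $\rho(\alpha)\ne0$, then each of the polynomials
$$\rho(\zeta_1,\dots,\zeta_l,\alpha_{l+1},\dots,\alpha_{15}),\qquad 1\le l\le15,$$
in $\zeta$ is nonzero. Choose $\zeta\in\Z^{15}$ at which none of them vanishes,
both for $\alpha=0$ and for $\alpha=\ga$. Changing one coordinate at a time, we
get $N(v)=N(u(\zeta)v)=N(v')$.

{\it Step 4: vectors of rank zero.}
For such a vector put $N(v)=N(u(\ga)v)$, where $\ga$ is chosen so that $u(\ga)v$
has nonzero rank. This is possible by Lemma \ref{rank}, and the result is
independent of $\ga$ by Step 3. The extended function is $P^-$-invariant.

It remains to show that $N(e^\eta v)=N(v)$ for $\eta=e_ie_j$ and $r(v)=0$. By
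Lemma \ref{rank} there is $\ga$ with $\langle\eta,\ga\rangle=0$ such that
$u(\ga)e^\eta v$ has nonzero rank. By Lemma \ref{comm},
$u(\ga)e^\eta=e^\eta g$ for some $g\in P^-$. Then $gv$ has nonzero rank, and
$$N(e^\eta v)=N(u(\ga)e^\eta v)=N(e^\eta gv)=N(gv)=N(v).$$
Thus $N$ is $\Ga$-invariant.

The equality $\DT(A,v)=N(v)$ for nonzero rank is Theorem \ref{count}. Suppose
that $v$ is positive of rank zero. Then $c^2$ is positive definite, so $c$ or
$-c$ is ample. For an ample $\ga\in\NS(\hat A)$ we have
$\langle c,\ga\rangle\ne0$, so $u(k\ga)v$ has nonzero rank for large $k$. We
conclude by Lemma \ref{pos} and \eqref{weil}.
\end{proof}

The sheaves of Chern character $(1,0,-\beta,n)$ are the ideal sheaves of
subschemes $Z$ with $[Z]=\beta$ and $\chi(\mathcal O_Z)=-n$, twisted by elements
of $\hat A$. So $N([d_1,d_2,d_3;n])$ is the reduced invariant of \cite{BOPY} that
counts curves of type $(d_1,d_2,d_3)$ modulo translations. For type $(1,1,d)$
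this invariant is the coefficient $a(4d-n^2)$ in \eqref{jac}. The formula appears
in \cite{BOPY}, and it is proved with the Behrend weight in \cite{OS}. Combining
it with Proposition \ref{orbits} and Theorem \ref{main}, we obtain the following.

\begin{thm}\label{formula}
Let $v$ be a primitive positive class on an abelian threefold $A$. Then
$\DT(A,v)$ is equal to a reduced curve counting invariant with the same value of
$\De$. If $v$ is projective, then $\DT(A,v)=a(\De(v))$. More generally,
$N(v)=a(\De(v))$ for every projective $v\in S$ with $\De(v)>0$.\qed
\end{thm}

Observe that these numbers are positive. Indeed, every factor in \eqref{jac} has
nonnegative coefficients, and every positive $D\equiv0,3\pmod4$ has the form
$4d-n^2$ with $n\in\{0,1\}$. So $a(D)$ is at least the coefficient of $y^nz^d$ in
$(y+2+y^{-1})(1-z)^{-4}$. The first values are $a(3)=8$, $a(4)=12$, $a(7)=39$,
$a(8)=56$ and $a(11)=152$.

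\begin{cor}
Let $d_1\mid d_2\mid d_3$ be positive integers with $4d_1d_2d_3>n^2$ and
$\gcd(n,d_2)=1$. Then the reduced invariant counting curves of type
$(d_1,d_2,d_3)$ and Euler characteristic $n$ is $a(4d_1d_2d_3-n^2)$.\qed
\end{cor}

This agrees with the multiple cover formula conjectured in \cite{BOPY}. By
Theorem \ref{formula}, the remaining cases of that formula determine $\DT(A,v)$
for all primitive positive classes.

\begin{ex}
Let $(A,\theta)$ be principally polarized with $\End(A)=\Z$, and let
$v=(2,\theta,-\theta^2/2,0)$. Then $q=3\theta^2/2$, $t=8$ and $\De=11$. So $v$ is
projective by Proposition \ref{orbits}(a), and $\DT(A,v)=152$. The ranks of the
images of $v$ under autoequivalences are, up to sign, values of the cubic form
$2x^3+3x^2y-3xy^2$. These are all even, so no autoequivalence of $D^b(A)$ relates
this count to a count of curves.
\end{ex}

\section{Existence of semistable sheaves}

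\begin{thm}\label{exist}
Let $v\in S$ be any vector with $r>0$ and $\De(v)>0$, and let $A$ be admissible
for $v$. For example, $v$ may be a positive Hodge class of positive rank on $A$.

(a) For every general polarization there is a Gieseker semistable sheaf of class
$v$ on $A$. It is stable if $v$ is primitive.

(b) For every polarization there is a slope semistable torsion free sheaf of
class $v$ on $A$.
\end{thm}

\begin{proof}
Part (b) follows from (a) and Lemma \ref{general}(b), and the last assertion of
(a) is Lemma \ref{general}(a). The number $\De(v)$ is an integer by Proposition
\ref{orbits}(a), and we prove existence in (a) by induction on it. Let $h$ be
general. If $v$ is projective, then
$$\DT(A,h,v)=a(\De(v))\ne0$$
by Theorems \ref{count} and \ref{formula}. So $M(A,h,v)$ is not empty.

Otherwise, for some prime $p$ there is a nonzero $(\xi,x)\in(V\oplus V^*)/p$ that
annihilates $v$ modulo $p$. If $p$ divides $v$, we choose it with $x=0$. In both
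cases below we construct a lattice $V'$ commensurable with $V$ and a vector
$v'\in\La^{ev}V'$. We denote by $A'$ the threefold isogenous to $A$ with
$H^1(A',\Z)=V'$.

Suppose that $x=0$. Choose a basis with $e_1\equiv\xi$. Then $v=e_1w+pw'$ with
$w,w'\in\La\langle e_2,\dots,e_6\rangle$. Put
$V'=\langle e_1/p,e_2,\dots,e_6\rangle$ and $v'=v/p$. Then $v=f_*v'$ for the
isogeny $f:A'\to A$.

Suppose that $x\neq0$. Applying $(\xi,x)$ twice to $v$, we get
$\langle\xi,x\rangle\equiv0$. So there is $\eta\in\La^2V$ with
$\iota_x\eta\equiv\xi$, and then $\iota_x(e^\eta v)\equiv0$. Replace $v$ by
$e^\eta v$, which does not affect the statement, and choose a basis with
$e_1^*\equiv x$. Now $v=pe_1w+w'$ with $w,w'$ as before. Put
$V'=\langle pe_1,e_2,\dots,e_6\rangle$ and $v'=v$. Then $v=f^*v'$ for the isogeny
$f:A\to A'$.

In both cases $v'$ has positive rank, $A'$ is admissible for it, and
\eqref{igusa} gives $\De(v')=\De(v)/p^2$. The class $B$ is the same for $v$ and
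$v'$. So $f_*$ in the first case, and $f^*$ in the second, is an exact functor
$\Phi$ on twisted sheaves that takes class $v'$ to class $v$. On a common cover
of $A$ and $A'$, it replaces the underlying sheaf by a sum of $p$ translates, or
leaves it unchanged. Hence $\Phi$ preserves $k$-semistability for each $k$, and
it preserves the class $\de$ of a subsheaf. It follows that $h$ is general for
$(A',v')$. By induction there is a semistable sheaf $F$ of class $v'$ on $A'$,
and $\Phi(F)$ is the required sheaf.
\end{proof}

\begin{rems}
1. Among Hodge classes with $r>0$ and $\De>0$, positivity is also necessary for
the conclusion of (b). Suppose that $q(v)$ is not positive definite. It is
nondegenerate by \eqref{igusa}, so the symmetric element
$s\in\End(A)\otimes\Q$ defined by $q(v)$ and a polarization $h$ has a negative
eigenvalue. Let $\lambda_j$ be the eigenvalues of $s$. If $f$ is a rational
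polynomial that is positive at all $\lambda_j$, then $h'=h\circ f(s)$ is a
polarization, and $q(v)h'$ is a positive multiple of
$\sum\lambda_jf(\lambda_j)$. This sum is negative for a suitable $f$. By
Bogomolov's inequality there is then no $h'$-slope semistable sheaf of class $v$.
In particular $\DT(A,v)=0$, by Theorem \ref{OPTthm}.

2. Theorem \ref{exist} contains the period-index bound of \cite{HP} over
$\mathbb C$. Let a Brauer class of period $m$ on $A$ be represented by $\eta/m$,
and let $h$ be an integral ample class. Put
$v=(m^2,\,m\eta,\,(\eta^2-kh^2)/2,\,n)$, with $n$ chosen so that
$|t(v)|\le m^4$. Then $q(v)=m^2kh^2/2$, so for large $k$ we have $\De(v)>0$ and
$A$ is admissible. We obtain a twisted sheaf of rank $m^2$, so the index divides
$m^2$.
\end{rems}

\end{document}
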